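\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title[Inverse problem for elastic waves and the BC method]{Recovering an elastic medium and its obstacles by the boundary control method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that wave measurements on an arbitrarily small part of the surface of a smooth isotropic elastic body in $\R^3$ determine both Lam\'e parameters, the density, and the cavities and rigid obstacles in the body. Measurements of duration $2T$ determine everything that a shear wave can reach in time $T$. No convexity, non-trapping or smallness assumption is made. The proof extends the boundary control method to a system with two wave speeds.
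\end{abstract}
\maketitle

\section{Introduction}

In imaging with waves one wants to find both the obstacles hidden in a body and the medium around them. For acoustic waves this can be done by the boundary control method \cite{Bel87,BK,Bel07}, which needs only a small part of the boundary and a finite time. For example, Oksanen \cite{Oks} used the method to locate sound-hard obstacles in a known background. In seismology and in the testing of solids, however, the waves are elastic and have two speeds, and the method has not been available. In this paper we prove the elastic counterpart of the acoustic uniqueness theorem, with the background and the obstacles both unknown.

A \emph{body} is a bounded connected open set $\Omega\subset\R^3$ with smooth boundary, together with functions $\lambda,\mu,\rho\in C^\infty(\overline\Omega)$ such that $\rho>0$, $\mu>0$ and $3\lambda+2\mu>0$. Each component of $\p\Omega$ is either free or clamped, and we write $\p_N\Omega$ and $\p_D\Omega$ for the two parts. Thus a bounded component of $\R^3\setminus\Omega$ is a cavity or a rigid obstacle. The displacement $u$ solves
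\begin{align*}
&\rho\,\p_t^2u-\Div\sigma(u)=0 &&\text{in }(0,\infty)\times\Omega,\\
&\sigma(u)\nu=f &&\text{on }(0,\infty)\times\p_N\Omega,\\
&u=0 &&\text{on }(0,\infty)\times\p_D\Omega,\\
&u|_{t=0}=\p_tu|_{t=0}=0 &&\text{in }\Omega,
\end{align*}
where $\sigma(u)=\lambda(\Div u)I+2\mu e(u)$, $e(u)$ is the symmetric part of $\nabla u$, and $\nu$ is the outer unit normal. The pressure and shear speeds are
\[
c_p=\sqrt{(\lambda+2\mu)/\rho}\ >\ c_s=\sqrt{\mu/\rho}.
\]
Measurements on a nonempty open set $\Gamma\subset\p_N\Omega$ are described by the Neumann-to-Dirichlet operator
\[
\Lambda_{T,\Gamma}:f\mapsto u|_{(0,T)\times\Gamma},\qquad f\in C_0^\infty((0,T)\times\Gamma;\R^3).
\]

\subsection{Statement of the results}
The \emph{shear length} of a path $\gamma$ is $\int|\dot\gamma|/c_s$. Let $\Omega(T)$ be the set of points of $\Omega$ that can be reached from $\Gamma$ by a path of shear length less than $T$ which lies in $\Omega$ except for its initial point.

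\begin{theorem}\label{thm_main}
Let $(\Omega_j,\lambda_j,\mu_j,\rho_j)$, $j=1,2$, be two bodies. Let $\Gamma$ be a nonempty open subset of both $\p_N\Omega_1$ and $\p_N\Omega_2$, and let the sets $\Omega_1$ and $\Omega_2$ coincide near $\Gamma$. If $\Lambda^1_{2T,\Gamma}=\Lambda^2_{2T,\Gamma}$, then $\Omega_1(T)=\Omega_2(T)$ and
\[
\lambda_1=\lambda_2,\qquad \mu_1=\mu_2,\qquad \rho_1=\rho_2\qquad\text{in }\Omega_1(T).
\]
If moreover $\Omega_1(T')=\Omega_1$ for some $T'<T$, then $\Omega_1=\Omega_2$ and the coefficients agree everywhere.
\end{theorem}

The theorem makes no claim about the region that pressure waves reach in time $T$ but shear waves do not, and it gives no stability estimate.

The core of the proof is a local statement. Write
\[
Lu=-\rho^{-1/2}\Div\sigma(\rho^{-1/2}u),\qquad C(t)=\cos(t\sqrt L).
\]
The operator $L$ is self-adjoint in the unweighted space $L^2$, either on $\R^3$ or on a body with the homogeneous boundary conditions.

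\begin{theorem}\label{thm_local}
Let $(\lambda_j,\mu_j,\rho_j)$, $j=1,2$, be coefficients as above on $\R^3$, constant outside a compact set. Suppose that they agree in an open ball $B$, and that for some $T>0$
\begin{equation}\label{eq_data}
1_BC_1(t)1_B=1_BC_2(t)1_B,\qquad |t|<T.
\end{equation}
Then they agree in a neighborhood of $\overline B$.
\end{theorem}

To our knowledge, the earlier uniqueness theorems for general smooth media in the time domain all follow singularities along rays, and so need geometric hypotheses. Rachele \cite{Ra00b,Ra03} recovered the speeds and the density under assumptions that include the absence of caustics. Stefanov, Uhlmann and Vasy \cite{SUV} recovered the speeds under a strictly convex foliation condition; see \cite{Bha} for the density and \cite{CHKU} for interfaces in that setting. The static problem was solved for $\mu$ close to a constant in \cite{NU,ER}, and a recent preprint \cite{DD} gives logarithmic stability without this restriction. These static results use the whole boundary of a known domain and do not involve the density.

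The boundary control method has been extended to systems with a single speed, see e.g.\ \cite{KLS}. It rests on the fact that the waves produced in a given time are dense in $L^2$ of a domain of influence. With two speeds one knows only that their closure lies between the $L^2$ spaces of the shear and the pressure domains of influence. We refer to \cite{BL,Bel07} for this difficulty, and to \cite{BBI} for two-velocity systems in one dimension.

We do not try to describe this closure. Instead we study the isometry $U$ that takes each wave in the first medium to the wave with the same source in the second. Let $Z$ be the support of its kernel. The proof has three steps.
\begin{enumerate}
\item Unique continuation in each variable of the kernel restricts the normals of $Z$ to finitely many cones. As the sphere of directions is connected, $Z$ must be tangent to the diagonal at $\p B$.
\item If $Z$ lies within distance $D$ of the diagonal, then $U$ is almost a first order differential operator, and the speeds of the two media differ by $O(D^{3/2})$.
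\item This improved bound on the speeds and the restriction on the normals show that $Z$ lies within distance $D/2$ of the diagonal.
\end{enumerate}
Iterating the last two steps gives $D=0$.

Several ingredients are borrowed. The construction of $U$ uses the Blagove\v s\v censki\u\i\ identity, as is usual in the boundary control method. Kernels that solve one equation in each variable go back to the transmutation operators of inverse spectral theory. We also recall such kernels and their moments from recent work on the anisotropic Calder\'on problem, although no result from there is used. The unique continuation theorem is due to Eller, Isakov, Nakamura and Tataru \cite{EINT}, building on \cite{Tat}, and its formulation in terms of normals to the support follows \cite[Sections 8.5--8.6]{Hor}. The second step starts from a quantitative form of Peetre's theorem \cite{Pee} that local operators are differential.

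\section{Proof of the main theorem}

We prove Theorem \ref{thm_local} in Sections \ref{sec_uc}--\ref{sec_contr}, and deduce Theorem \ref{thm_main} in Section \ref{sec_global}. Waves and test functions are $\R^3$-valued. The speeds of the $j$th medium are denoted by $c_{p,j}$ and $c_{s,j}$.

\subsection{Unique continuation}\label{sec_uc}

We will use the following observation three times.

\begin{lemma}\label{lem_limit}
Let $Z$ and $Z_k$ be closed subsets of an open set in $\R^m$. Suppose that every accumulation point of every sequence $z_k\in Z_k$ is in $Z$, and that $z_0$ is the limit of one such sequence. If $F$ is smooth and $F|_Z$ has a local maximum at $z_0$, then for large $k$ the restriction of $F(z)-|z-z_0|^2$ to $Z_k$ has a local maximum at a point $z_k'$, with $z_k'\to z_0$.
\end{lemma}
\begin{proof}
Maximize over the intersection of $Z_k$ with a small closed ball centered at $z_0$. Any accumulation point $z$ of the maximizers lies in $Z$ and satisfies $F(z)-|z-z_0|^2\ge F(z_0)$. Hence $z=z_0$.
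\end{proof}

We need the following theorem \cite[Section 5]{EINT}. \emph{Suppose that a smooth solution of $(\p_t^2+L)w=0$ vanishes on one side of a smooth hypersurface. If the conormal $(\tau,\xi)$ at a point of the hypersurface satisfies $|\tau|\ne c_p|\xi|$ and $|\tau|\ne c_s|\xi|$, then $w$ vanishes near that point.} Notice that the case $c_s|\xi|<|\tau|<c_p|\xi|$ is included. The theorem rests on the fact that the displacement, its divergence and its curl solve a system of scalar wave equations coupled only through first order terms. Tataru's Carleman estimate applies to each of these equations at any noncharacteristic hypersurface, whether timelike or spacelike.

We use the theorem in this form: if $F$ is smooth and $F|_{\supp w}$ has a local maximum at $(t,x)$, then at that point
\begin{equation}\label{eq_holm}
|\p_tF|=c_i(x)|\p_xF|\quad\text{for some } i\in\{p,s\}.
\end{equation}
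This remains true for distributional solutions on $\R\times O$, with $O\subset\R^3$ open. Indeed, their mollifications in $t$ are smooth solutions by the ellipticity of $L$, and Lemma \ref{lem_limit} applies to the supports of the mollifications.

\begin{lemma}\label{lem_uc}
Let $w$ be a distributional solution of $(\p_t^2+L)w=0$ on $\R\times O$. Let $\gamma:[0,1]\to O$ have shear length less than $T$. If $w$ vanishes in a neighborhood of $(t_0-T,t_0+T)\times\{\gamma(0)\}$, then it vanishes near $(t_0,\gamma(1))$.
\end{lemma}
\begin{proof}
Let $m(x)$ be the minimum of $T$ and $\inf\{|t-t_0|;\ (t,x)\in\supp w\}$. This function is lower semicontinuous. Suppose that a smooth $\phi$ touches $(m^2+\epsilon)^{1/2}$ from below at $x$. If $m(x)=T$, then $\nabla\phi(x)=0$. Otherwise $\phi(x)-((t-t_0)^2+\epsilon)^{1/2}$ has a local maximum on $\supp w$ at a point over $x$, and \eqref{eq_holm} gives $c_s|\nabla\phi(x)|\le1$.

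A lower semicontinuous function on a ball whose proximal subgradients are bounded by a constant is Lipschitz with that constant \cite{CSW}. Applying this on small balls and letting $\epsilon\to0$, we see that $m$ is $1$-Lipschitz with respect to the shear length. As $m(\gamma(0))=T$, we have $m(\gamma(1))>0$.
\end{proof}

\subsection{The intertwining operator}

Assume the hypotheses of Theorem \ref{thm_local}. Let $c_->0$ be a lower bound for the two shear speeds, and let $c_+$ be an upper bound for the speed of propagation in both media. For a ball $B'\subset B$, let $B'_\delta$ be its open $\delta$-neighborhood, and let $H_j(B',s)$ be the closed span in $L^2(\R^3)$ of the functions $C_j(t)f$ with $f\in L^2(B')$ and $|t|<s$. Then
\begin{equation}\label{eq_sandwich}
L^2(B'_{c_-s})\subset H_j(B',s)\subset L^2(B'_{c_+s}).
\end{equation}
The second inclusion is the finite speed of propagation. For the first, let $w$ be orthogonal to $H_j(B',s)$. Then $C_j(t)w$ vanishes on $(-s,s)\times B'$, so $w=0$ in $B'_{c_-s}$ by Lemma \ref{lem_uc}.

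The identity $2C_j(t)C_j(t')=C_j(t+t')+C_j(t-t')$ and \eqref{eq_data} show that the inner product $(C_1(t)f,C_1(t')f')$ equals $(C_2(t)f,C_2(t')f')$ when $f,f'\in L^2(B)$ and $|t|,|t'|<T/2$. Hence there is a unitary operator
\[
U:H_1(B,T/2)\to H_2(B,T/2),\qquad UC_1(t)f=C_2(t)f.
\]
By the same identity, $UC_1(t)u=C_2(t)Uu$ for $u\in H_1(B,T/4)$ and $|t|<T/4$.

Put $N=B_{c_-T/4}$. By \eqref{eq_sandwich}, $U$ restricts to an isometry on $L^2(N)$. Differentiating twice at $t=0$ gives
\begin{equation}\label{eq_inter}
L_2Uu=UL_1u,\qquad u\in C_0^\infty(N).
\end{equation}
For $f\in L^2(B)$ we have $Uf=f$, and so $(Uu,f)=(u,f)$. Thus
\begin{equation}\label{eq_id}
Uu=u\ \text{ in }B,\qquad u\in L^2(N).
\end{equation}
Let $Z\subset\R^3\times N$ be the support of the Schwartz kernel $U(x,y)$.

\begin{lemma}\label{lem_Z}
The set $Z$ has the following properties.
\begin{enumerate}
\item[(a)] If $(x,y)\in Z$ and $x\in B$, then $x=y$.
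\item[(b)] If $(x,y)\in Z$, then $|x-y|\le(1+c_+/c_-)\dist(y,B)$.
\item[(c)] If $F$ is smooth and $F|_Z$ has a local maximum at $(x,y)$, then at that point
\[
c_{i,2}(x)|\p_xF|=c_{l,1}(y)|\p_yF|\quad\text{for some } i,l\in\{p,s\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (a) follows from \eqref{eq_id}. For (b), let $\delta=\dist(y,B)$ and let $\epsilon>0$ be small. Choose a ball $B'\subset B$ of radius $\epsilon/2$ whose center is within $\delta+\epsilon$ of $y$, and put $s=(\delta+2\epsilon)/c_-$. By \eqref{eq_sandwich}, $L^2(B(y,\epsilon))\subset H_1(B',s)$. The operator $U$ maps this space into $H_2(B',s)\subset L^2(B'_{c_+s})$. Letting $\epsilon\to0$ gives (b).

To prove (c), let $K(t,x,y)$ be the kernel of $C_2(t)U$ on $\R\times\R^3\times N$. By \eqref{eq_inter} and the symmetry of $L_1$, the columns of $K$ solve the second wave equation in $(t,x)$, and its rows solve the first wave equation in $(t,y)$.

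Suppose that a smooth function $G$, restricted to $\supp K$, has a local maximum at $(t_0,x_0,y_0)$. Choose $u_k\in C_0^\infty(B(y_0,1/k))$ so that the support of the wave $C_2(t)Uu_k$ comes within $1/k$ of $(t_0,x_0)$. The accumulation points of these supports lie in the slice of $\supp K$ at $y=y_0$. Lemma \ref{lem_limit} and \eqref{eq_holm} therefore give $|\p_tG|=c_{i,2}(x_0)|\p_xG|$ for some $i$. Exchanging the roles of $x$ and $y$, we obtain
\begin{equation}\label{eq_two}
c_{i,2}(x_0)|\p_xG|=|\p_tG|=c_{l,1}(y_0)|\p_yG|\quad\text{for some } i,l\in\{p,s\}.
\end{equation}

Now let $F|_Z$ have a local maximum at $z_0$, with $F(z_0)=0$. If $(t,x,y)\in\supp K$, then by the finite speed of propagation there is $x'$ with $(x',y)\in Z$ and $|x-x'|\le c_+|t|$. Hence $F(z)\le C|t|$ for $(t,z)\in\supp K$ near $(0,z_0)$. Also $(0,z_0)\in\supp K$, since $K$ is continuous in $t$ with values in distributions. Maximize
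\[
G(t,z)=F(z)-|z-z_0|^2-Mt^2
\]
over the part of $\supp K$ in a small closed neighborhood of $(0,z_0)$. The maximum is nonnegative, so a maximizer satisfies $|t|\le C/M$ and $|z-z_0|^2\le C^2/(4M)$. For large $M$ it is a local maximum on $\supp K$, and \eqref{eq_two} holds there. Letting $M\to\infty$ gives (c).
\end{proof}

\subsection{The support is tangent to the diagonal}

Fix a point of $\p B$. We choose coordinates in which it is the origin and $e_3$ is the outer normal of $B$ there. The speeds of the two media agree at the origin, and we write $\kappa=c_p(0)/c_s(0)>1$.

\begin{lemma}\label{lem_tangent}
We have $|x-y|=o(|y|)$ as $y\to0$ with $(x,y)\in Z$.
\end{lemma}
\begin{proof}
Let $Z^*$ be the union of the diagonal of $\R^3\times\R^3$ and the set of all limits of sequences
\[
\Big(\frac{x_k-z_k}{r_k},\frac{y_k-z_k}{r_k}\Big),\qquad (x_k,y_k)\in Z,\quad z_k\in\p B,\quad z_k\to0,\quad r_k\to0^+.
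\]
By Lemma \ref{lem_Z}(b), it is enough to show that $Z^*$ is the diagonal.

The set $Z^*$ is closed. It is invariant under dilations, and under translations by $(v,v)$ with $v\perp e_3$. By Lemma \ref{lem_Z}(a) and (b), a point $(x,y)\in Z^*$ is on the diagonal if $x_3<0$ or $y_3\le0$, and it always satisfies $|x-y|\le C|y_3|$. At a local maximum of a smooth function $F$ on $Z^*$ we have
\begin{equation}\label{eq_quant}
|\p_yF|=q|\p_xF|\quad\text{for some } q\in\{\kappa^{-1},1,\kappa\}.
\end{equation}
On the diagonal this holds because $\p_xF=-\p_yF$. At the other points it follows from Lemma \ref{lem_Z}(c) and Lemma \ref{lem_limit}, applied to the rescaled copies of $Z$.

The set $Q=\{x-e_3;\ (x,e_3)\in Z^*\}$ is compact, contains $0$, and lies in $\{v_3\ge-1\}$. Its support function $H(\omega)=\max_{v\in Q}\omega\cdot v$ is continuous and nonnegative on the unit sphere, and $H(-e_3)\le1$. By the invariance of $Z^*$, the function
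\[
F(x,y)=\omega\cdot(x-y)-H(\omega)y_3
\]
is nonpositive on $Z^*\cap\{y_3>0\}$, and it vanishes at some point $(x,e_3)\in Z^*$. Thus \eqref{eq_quant} gives
\[
|\omega+H(\omega)e_3|\in\{\kappa^{-1},1,\kappa\},\qquad |\omega|=1.
\]
The left side is continuous and the sphere is connected, so the left side is constant. It is at least $1$ for $\omega=e_3$ and at most $1$ for $\omega=-e_3$. Hence it equals $1$, that is,
\[
H(\omega)\,(H(\omega)+2\omega_3)=0.
\]
This gives $H=0$ for $\omega_3\ge0$. On the connected set $\{\omega_3<0\}$ either $H=0$ identically or $H=-2\omega_3$ identically, and the latter contradicts $H(-e_3)\le1$. Therefore $Q=\{0\}$, and $Z^*$ is the diagonal.
\end{proof}

\subsection{Moments of the kernel}

Let $r>0$ be small. We take $x/r$ as the new variable, replace $L_j$ by $r^2L_j$, and keep the notation. From now on $U$ acts only on functions supported in $B(0,10)$, and $Z$ is restricted to $|y|<10$. The rescaled objects have the following properties.
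\begin{itemize}
\item The operators $L_j$ are uniformly elliptic, and each derivative of their coefficients is bounded, uniformly in $r$. The gradients of the speeds are $O(r)$.
\item By \eqref{eq_inter} and elliptic regularity, $\|Uu\|_{H^{2k}}\le C_k\|u\|_{H^{2k}}$ for $u\in C_0^\infty(B(0,10))$, uniformly in $r$.
\item By Lemma \ref{lem_tangent}, $|x-y|\le D_0$ on $Z$, where $D_0=D_0(r)>0$ tends to zero with $r$.
\item The ball $B$ increases to the half-space $\{x_3<0\}$ as $r\to0$.
\end{itemize}

Let $\psi(x)=|x+e_3|-1$ and $O_s=\{\psi<s\}$. For small $r$ the ball $O_0$ is contained in $B$. Fix $s_0\in(0,1)$ so small that, for all small $r$,
\begin{equation}\label{eq_lens}
|\nabla\psi-e_3|\le1/4\quad\text{on }\overline{O_{s_0}}\setminus B.
\end{equation}
We say that $Z$ has \emph{width $D$ over $O_s$} if $|x-y|\le D$ whenever $(x,y)\in Z$ and at least one of $x$, $y$ is in $O_s$. In what follows $s_0/2\le s\le s_0$ and $0<D\le D_0$, and the constants do not depend on $r$, $s$ or $D$.

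\begin{lemma}\label{lem_moment}
Let $r$ be small, and let $Z$ have width $D$ over $O_s$. Then in $O_{s-D}$ the coefficients of $L_2-L_1$ are bounded by $CD^{1/2}$, and
\[
|c_{p,2}-c_{p,1}|+|c_{s,2}-c_{s,1}|\le CD^{3/2}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: notation.} We write $g=\cO(D^m)$ if $\|g\|_{C^k(O_{s-D})}\le C_{k,\epsilon}D^{m-\epsilon}$ for all $k$ and all $\epsilon>0$. For a differential operator this refers to its coefficients.

Suppose that each derivative of $g$ is uniformly bounded, and that
\begin{equation}\label{eq_weak}
|(g,v)|\le CD^m\|v\|_{C^2},\qquad v\in C_0^\infty(O_{s-D}).
\end{equation}
Then $g=\cO(D^m)$. To see this, take a mollifier at scale $\delta$ that is supported in a cone pointing into the ball and has $n$ vanishing moments. Testing with its derivatives gives $|\nabla^kg|\le C(D^m\delta^{-5-k}+\delta^n)$. Then take $\delta=D^{m/n}$ with $n$ large.

\emph{Step 2: approximation by a differential operator.} Fix a scalar $\chi\in C_0^\infty(B(0,10))$ that equals $1$ on $B(0,9)$. Define matrix-valued functions $a$ and $a^k$ by
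\[
a\,v=U(\chi v),\qquad a^kv=U(\chi y_kv)-x_kU(\chi v),\qquad v\in\R^3,
\]
and let $P=a+\sum_ka^k\p_k$. Each derivative of $a$ and $a^k$ is uniformly bounded. By \eqref{eq_id}, $a=I$ and $a^k=0$ in $O_0$.

For $x\in O_s$, the value $Uu(x)$ does not change if $u$ is multiplied by a cutoff that equals $1$ on $B(x,2D)$ and is supported in $B(x,3D)$. The inequality $\|w\|_{L^\infty}\le C\|w\|_{L^2}^{1/4}\|w\|_{H^2}^{3/4}$ and the bounds for $U$ in $L^2$ and $H^2$ then give
\[
|Uu(x)|\le C\sum_{k=0}^2D^k\sup_{B(x,3D)}|\nabla^ku|.
\]
We apply this to $\chi(y)(y_k-x_k)v$, and to the remainder in the first order Taylor expansion of $u$ at $x$. It follows that in $O_s$
\begin{equation}\label{eq_taylor}
|a^k|\le CD,\qquad |(U-P)u|\le CD^2\|u\|_{C^2}.
\end{equation}
In particular, $a^k=\cO(D)$.

Let $u$ be $\chi$ times a vector monomial of degree at most three, and let $v\in C_0^\infty(O_{s-D})$. Then $Uv$ is supported in $O_s$. By \eqref{eq_inter}, and since $U$ is an isometry,
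\begin{align*}
((L_2P-PL_1)u,v)&=((P-U)u,L_2v)-((P-U)L_1u,v),\\
((P^*P-I)u,v)&=(Pu,Pv)-(Uu,Uv).
\end{align*}
By \eqref{eq_taylor}, both expressions satisfy \eqref{eq_weak} with $m=2$. A differential operator of order at most three is determined by its values on these monomials. Hence
\begin{equation}\label{eq_approx}
L_2P-PL_1=\cO(D^2),\qquad P^*P-I=\cO(D^2).
\end{equation}

\emph{Step 3: a first estimate.} The principal symbol of $L_j$ is
\[
\ell_j(\eta)=\alpha_j|\eta|^2I+\beta_j\eta\eta^T,\qquad \alpha_j=c_{s,j}^2,\quad\beta_j=c_{p,j}^2-c_{s,j}^2>0.
\]
Since $a^k=\cO(D)$, the relations \eqref{eq_approx} give $\ell_2a-a\ell_1=\cO(D)$ and $a^Ta=I+\cO(D)$. Apply the first of these to a unit vector $\eta$, and project onto $\eta^\perp$. For small $r$ the number $\alpha_2-\alpha_1-\beta_1$ is bounded away from zero, so the projection of $a\eta$ is $\cO(D)$.

Only scalar matrices have every vector as an eigenvector. Hence $a=a_*I+\cO(D)$, where $a_*=\tr a/3$, and $a_*^2=1+\cO(D)$. As $a_*$ is continuous and equals $1$ in $O_0$, we get $a=I+\cO(D)$. Thus $X=P-I$ is $\cO(D)$, and \eqref{eq_approx} gives
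\[
L_2-L_1=\cO(D).
\]
This proves the first claim. It also allows us to linearize \eqref{eq_approx}:
\begin{equation}\label{eq_lin}
L_2-L_1+[L_1,X]=\cO(D^2),\qquad X+X^*=\cO(D^2).
\end{equation}

\emph{Step 4: the third order terms.} Write $A(\eta)=\sum_ka^k\eta_k$. The highest order terms in \eqref{eq_lin} give
\[
[\eta\eta^T,A(\eta)]=\cO(D^2),\qquad A(\eta)-A(\eta)^T=\cO(D^2).
\]
Suppose first that the right sides vanish. Then the quadratic map $A(\eta)\eta$ is parallel to $\eta$, and so equals $(b\cdot\eta)\eta$ for some $b\in\R^3$. The tensor $a^k_{il}-b_k\delta_{il}$ is symmetric in $i,l$ and antisymmetric in $l,k$, and therefore it is zero. As this is a linear system with constant coefficients in a finite dimensional space, in general
\[
a^k=b_kI+\cO(D^2),\qquad b_k=\tr a^k/3.
\]
The vector field $b$ vanishes in $O_0$.

\emph{Step 5: the second order terms.} Let $J_{ik}=\p_ib_k$. The first order part of $L_1$ commutes with $b\cdot\nabla$ up to an operator of order one. Hence the second order terms in \eqref{eq_lin} give
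\begin{multline}\label{eq_second}
\ell_2-\ell_1-b\cdot\nabla_x\ell_1+2\alpha_1(\eta\cdot J\eta)I\\
+\beta_1\big(J\eta\eta^T+\eta\eta^TJ^T\big)+\beta_1[\eta\eta^T,a]=\cO(D^2).
\end{multline}
Let $|\eta|=1$, and evaluate this as a quadratic form on a unit vector orthogonal to $\eta$. We obtain
\begin{equation}\label{eq_alpha}
\alpha_2-\alpha_1-b\cdot\nabla\alpha_1+2\alpha_1\,\eta\cdot J\eta=\cO(D^2).
\end{equation}
Only the last term on the left depends on $\eta$. Therefore the symmetric part $E$ of $J$ satisfies $E=\phi I+\cO(D^2)$, where $\phi=\tr E/3$. In other words, $b$ is almost a conformal Killing field.

For distinct indices $i,k,l$ we have the compatibility identities
\begin{align*}
\p_k^2E_{ii}+\p_i^2E_{kk}&=2\p_i\p_kE_{ik},\\
\p_k\p_lE_{ii}&=\p_i\p_lE_{ik}+\p_i\p_kE_{il}-\p_i^2E_{kl}.
\end{align*}
They show that $\p_i^2\phi+\p_k^2\phi$ and $\p_k\p_l\phi$ are $\cO(D^2)$. Since the dimension is three, all second derivatives of $\phi$ are $\cO(D^2)$. Integrating along segments from the center of $O_0$, where $b$ vanishes, we get $\phi=\cO(D^2)$ and so $E=\cO(D^2)$. The identity $\p_i\p_kb_l=\p_iE_{kl}+\p_kE_{il}-\p_lE_{ik}$ and another integration give $b=\cO(D^2)$.

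Now \eqref{eq_alpha} yields $\alpha_2-\alpha_1=\cO(D^2)$. Evaluating \eqref{eq_second} as a quadratic form on $\eta$ eliminates the commutator, and yields $\beta_2-\beta_1=\cO(D^2)$. The second claim follows.
\end{proof}

\subsection{Contraction of the support}\label{sec_contr}

\begin{lemma}\label{lem_contr}
There is a constant $C_*$ such that the following holds for all small $r$. If $Z$ has width $D$ over $O_s$, then it has width $D/2$ over $O_{s-C_*D}$.
\end{lemma}
\begin{proof}
Let $s_1=s-D$, and consider points $(x,y)\in Z$ with $y\in\overline{O_{s_1}}$. By Lemma \ref{lem_moment} and the bound on the gradients of the speeds,
\begin{equation}\label{eq_same}
\Big|\frac{c_{i,2}(x)}{c_{i,1}(y)}-1\Big|\le\theta D,\qquad i\in\{p,s\},
\end{equation}
where $\theta=C(r+D_0^{1/2})$ tends to zero with $r$. For $i\ne l$, the ratio $c_{i,2}(x)/c_{l,1}(y)$ is within $O(r)$ of $\kappa$ or $\kappa^{-1}$. Thus there is $\epsilon_0\in(0,1/4)$, depending only on $\kappa$, such that for small $r$
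\begin{equation}\label{eq_mixed}
\Big|\frac{c_{i,2}(x)}{c_{l,1}(y)}-1\Big|>\epsilon_0,\qquad i\ne l.
\end{equation}

Choose a smooth function $h$ on $[0,s_1]$ such that
\[
4\theta D\le h'\le\epsilon_0,\qquad h(s_1)\ge D,\qquad h(z)=4\theta Dz\ \text{ for } z\le s_1-2D/\epsilon_0.
\]
Let $\omega$ be a unit vector with $|\omega_3|\ge4/5$. We maximize
\[
F(x,y)=\omega\cdot(x-y)-h(\psi(y))
\]
over the compact set of those $(x,y)\in Z$ with $y\in\overline{O_{s_1}}\setminus B$.

Suppose that the maximum is positive. At a maximizer $y\notin\overline B$, by Lemma \ref{lem_Z}(b), and $\psi(y)<s_1$, since $h(s_1)\ge D$. Hence it is a local maximum on $Z$. There $|\p_xF|=1$, and $|\p_yF|=q$, where $q=|\omega+h'\nabla\psi|$. By \eqref{eq_lens} we have $|\omega\cdot\nabla\psi|\ge1/2$. Thus $|q^2-1|\ge3h'/4$ and $q+1\le9/4$, and so
\[
\theta D<h'/3\le|q-1|\le h'\le\epsilon_0.
\]
On the other hand, Lemma \ref{lem_Z}(c) says that $q=c_{i,2}(x)/c_{l,1}(y)$ for some $i$ and $l$. This contradicts \eqref{eq_same} if $i=l$, and \eqref{eq_mixed} if $i\ne l$.

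Therefore $F\le0$. Recalling that $x=y$ when $y\in B$, we get $\omega\cdot(x-y)\le4\theta D$ for all $(x,y)\in Z$ with $y\in O_{s_1-2D/\epsilon_0}$. The vectors $\omega=\pm e_3$ and $\omega=\pm(3e_k+4e_3)/5$, $k=1,2$, give $|x-y|\le20\theta D$, and this is at most $D/2$ for small $r$. If instead $x\in O_{s_1-2D/\epsilon_0-D}$, then $y\in O_{s_1-2D/\epsilon_0}$. So we may take $C_*=2+2/\epsilon_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Fix $r$ so small that the preceding lemmas apply and $2(C_*+1)D_0<s_0/2$. The set $Z$ has width $D_0$ over $O_{s_0}$. By induction and Lemma \ref{lem_contr}, it has width $2^{-n}D_0$ over $O_{s_0-2C_*D_0}$ for every $n$. Lemma \ref{lem_moment} then shows that $L_1=L_2$ in $O_{s_0/2}$, which is a neighborhood of the origin. In particular, the speeds agree there.

For a constant vector $v$ we have $L_j(\rho_j^{1/2}v)=0$. Thus $(\rho_1^{1/2}-\rho_2^{1/2})v$ is a time-independent solution of the wave equation in $O_{s_0/2}$, and it vanishes in $O_0$. By Lemma \ref{lem_uc}, $\rho_1=\rho_2$ in $O_{s_0/2}$. Hence the Lam\'e parameters agree there too. As the origin was an arbitrary point of $\p B$, the proof is complete.
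\end{proof}

\subsection{From balls to the whole body}\label{sec_global}

In this section $C_j(t)$ is defined by using the homogeneous boundary conditions of the $j$th body.

\begin{lemma}\label{lem_path}
Suppose that the coefficients of two bodies agree in an open set $V\subset\Omega_1\cap\Omega_2$, and that $1_VC_1(t)1_V=1_VC_2(t)1_V$ for $|t|<2T$. Let $\gamma:[0,1]\to\Omega_1$ start in $V$ and have shear length less than $T$ in the first body. Then $\gamma$ lies in $\Omega_2$, and the coefficients agree near $\gamma$.
\end{lemma}
\begin{proof}
Let $B^s=B(\gamma(s),\epsilon)$ and $G_s=\bigcup_{s'\le s}B^{s'}$. Choose $\epsilon>0$ and $T_0<T$ so that $B^0\subset V$, $\overline{G_1}\subset\Omega_1$, and for each $s$ every point of $B^s$ is joined to $\gamma(0)$ in $G_s$ by a path of shear length less than $T_0$. Call $s$ good if $G_s\subset\Omega_2$ and the coefficients agree in $G_s$. The good values form a closed interval containing $0$. It is enough to show that if $s$ is good and $B=B^s$, then $\overline B\subset\Omega_2$ and the coefficients agree near $\overline B$.

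For $f\in C_0^\infty(B^0)$, the function $(C_1(t)-C_2(t))f$ solves the wave equation in $\R\times G_s$. It vanishes in $B^0$ for $|t|<2T$, and so by Lemma \ref{lem_uc} it vanishes in $B$ for $|t|<2T-T_0$. As $C_j(t)$ is symmetric, we can exchange the source and the receiver and repeat the argument. We obtain
\begin{equation}\label{eq_moved}
1_BC_1(t)1_B=1_BC_2(t)1_B,\qquad |t|<2(T-T_0).
\end{equation}

Suppose that there is a point $x_*\in\p B\cap\p\Omega_2$. For $f\in C_0^\infty(B)$, the waves $C_j(t)f$ are smooth up to the boundary. By \eqref{eq_moved} they have the same derivatives at $x_*$ for small $|t|$. The boundary condition of the second body at $x_*$, whether free or clamped, thus gives a nonzero distribution $E$ supported at $x_*$ such that $(E,C_1(t)f)=0$ for all such $f$ and $t$. Then the wave $C_1(t)E$ vanishes in $B$ for small $|t|$. Since $x_*\in\Omega_1\cap\p B$, Lemma \ref{lem_uc} gives $E=0$, a contradiction. Hence $\overline B\subset\Omega_2$.

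Now modify the coefficients outside a neighborhood of $\overline B$ so that they are defined on $\R^3$ and constant outside a compact set. By the finite speed of propagation, \eqref{eq_moved} still holds for small $|t|$. Theorem \ref{thm_local} shows that the coefficients agree near $\overline B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\gamma$ be a path from $y_0\in\Gamma$ into $\Omega_1$ of shear length less than $T$. Push a small part of $\Gamma$ around $y_0$ smoothly outward. This adds the same open cap $V$ to both bodies, and we let its outer surface be free. By Lemma \ref{lem_bd} in the appendix, the coefficients have a common smooth extension to $\overline V$.

Consider a smooth source that is compactly supported in $(0,2T)\times V$. Let $u_1$ be the wave that it produces in the first enlarged body. The traction $f$ of $u_1$ on $\p_N\Omega_1$ is smooth, vanishes near $t=0$, and is supported in a compact part of $\Gamma$. Let $u_2$ be the wave in $\Omega_2$ with the traction $f$. By the hypothesis and causality, $u_1=u_2$ on $(0,2T)\times\Gamma$. Hence, for $t<2T$, the function that equals $u_1$ in $V$ and $u_2$ in $\Omega_2$ is the wave produced by the same source in the second enlarged body.

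By Duhamel's formula, the enlarged bodies satisfy $1_VC_1(t)1_V=1_VC_2(t)1_V$ for $|t|<2T$. Prolong $\gamma$ slightly so that it starts in $V$, and apply Lemma \ref{lem_path}. We see that the original path runs in $\Omega_2$ and that the coefficients agree along it. Thus $\Omega_1(T)\subset\Omega_2(T)$, and the coefficients agree in $\Omega_1(T)$. The opposite inclusion follows by symmetry.

Finally, suppose that $\Omega_1(T')=\Omega_1$ with $T'<T$. By what we have proved, $\Omega_1=\Omega_2(T')=\Omega_2(T)$. The closure of $\Omega_2(T')$ in $\Omega_2$ is contained in $\Omega_2(T)$. Hence $\Omega_1$ is both open and closed in the connected set $\Omega_2$, and $\Omega_1=\Omega_2$.
\end{proof}

\section*{Appendix: Determination at the boundary}

For the Dirichlet-to-Neumann operator the following result is due to Rachele \cite{Ra00a}; see also \cite{HNZ}, where the Laplace transform is used as below. We include a proof for our local Neumann data.

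\begin{lemma}\label{lem_bd}
Under the hypotheses of Theorem \ref{thm_main}, the differences $\lambda_2-\lambda_1$, $\mu_2-\mu_1$ and $\rho_2-\rho_1$ vanish to infinite order on $\Gamma$.
\end{lemma}
\begin{proof}
For $z>1$ and $f\in C_0^\infty(\Gamma)$, let $v_j$ solve $z^2\rho_jv_j=\Div\sigma_j(v_j)$ in $\Omega_j$, with the traction $f$ on $\p_N\Omega_j$ and $v_j=0$ on $\p_D\Omega_j$. Fix a nonzero $\phi\ge0$ in $C_0^\infty((0,T))$. Then $v_j$ is the Laplace transform in time of the wave with the traction $\phi(t)f$, divided by the Laplace transform of $\phi$. This wave has $H^1$ norm at most $C(1+t)\|f\|_{L^2}$, and the two waves agree on $\Gamma$ for $t<2T$. Hence
\begin{equation}\label{eq_lap}
\|v_1-v_2\|_{L^2(\Gamma)}\le Ce^{-zT}\|f\|_{L^2(\Gamma)}.
\end{equation}

Place a point of $\Gamma$ at the origin, with the inner normal $e_3$. Near the origin take $f(x)=zf_0(zx_1,zx_2)$, where $f_0\in C_0^\infty(\R^2)$, and let $V_j(x)=v_j(x/z)$. The function $V_j$ solves the equation with $z=1$ in $z\Omega_j$, with the coefficients evaluated at $x/z$. Korn's inequality holds in $z\Omega_j$ uniformly in $z$. Testing the equation with $e^{2c|x|}V_j$, for small $c>0$, gives
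\begin{equation}\label{eq_agmon}
\|e^{c|x|}V_j\|_{H^1(z\Omega_j)}\le C.
\end{equation}
After the boundary is flattened, $V_j$ converges in $H^1$ on bounded sets as $z\to\infty$. The limit $W_j$ is the decaying solution in $\{x_3>0\}$ with the traction $f_0$ and the coefficients frozen at the origin.

By \eqref{eq_lap}, the two half-space problems have the same Neumann-to-Dirichlet operator, which is a Fourier multiplier. At the frequency $(\xi,0)$ its entry in the direction $e_2$ is $(\mu^2\xi^2+\mu\rho)^{-1/2}$. At the frequency zero its entry in the direction $e_3$ is $(\rho(\lambda+2\mu))^{-1/2}$. These determine $\mu$, $\rho$ and $\lambda$, so the coefficients agree on $\Gamma$. In particular $W_1=W_2$, and we call this function $W$.

Suppose now that the three differences are $O(\dist(x,\Gamma)^k)$ near each point of $\Gamma$, with $k\ge1$. Their Taylor terms of order $k$ at the origin have the form $x_3^k\lambda_*$, $x_3^k\mu_*$ and $x_3^k\rho_*$, with constants $\lambda_*,\mu_*,\rho_*$. Let $O$ be a small neighborhood of the origin in which $\Omega_1$ and $\Omega_2$ coincide. Test the equation for each $V_j$ with the other solution, cut off to $zO$, and subtract. By \eqref{eq_lap} and \eqref{eq_agmon}, the integral over $z(O\cap\Omega_1)$ of
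\[
(\lambda_2-\lambda_1)\Div V_1\Div V_2+2(\mu_2-\mu_1)\,e(V_1):e(V_2)+(\rho_2-\rho_1)\,V_1\cdot V_2
\]
is exponentially small in $z$. Multiplying by $z^k$ and letting $z\to\infty$, we get
\[
\int_{x_3>0}x_3^k\big(\lambda_*|\Div W|^2+2\mu_*|e(W)|^2+\rho_*|W|^2\big)\,dx=0.
\]

This holds for every $f_0$. By Plancherel's formula, the same identity holds, with integration in $x_3$ only, for each decaying solution with a single tangential frequency. Take $W=e_2e^{i\xi x_1-qx_3}$, where $q=(\xi^2+\rho/\mu)^{1/2}$. We obtain $\mu_*(\xi^2+q^2)+\rho_*=0$ for all $\xi$, so $\mu_*=\rho_*=0$. Then $W=e_3e^{-x_3/c_p}$ gives $\lambda_*=0$. The claim follows by induction on $k$.
\end{proof}

\end{document}
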